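\documentclass[letterpaper,UKenglish]{lipics-v2019}
\usepackage{mathtools,amssymb,thmtools,thm-restate}
\usepackage[shortlabels]{enumitem}
\nolinenumbers
\hideLIPIcs

\newcommand{\sh}{\mathrm{sh}}
\newcommand{\Hor}{\mathsf{Hor}}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\acc}{\mathsf{acc}}
\newcommand{\rej}{\mathsf{rej}}
\newcommand{\EXP}{\textup{\textsf{EXPSPACE}}}
\newcommand{\TWOEXP}{\textup{\textsf{2EXPSPACE}}}
\newcommand{\PSP}{\textup{\textsf{PSPACE}}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\title{The Complexity of the Star Height Problem}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
The star height of a regular language is the least nesting depth of stars in a
regular expression that defines it. Kirsten's algorithm computes it in
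exponential space from a deterministic automaton, and in doubly exponential space
from a non-deterministic one. The known lower bounds, however, stop at \PSP.

We show that both upper bounds are optimal. For every fixed $h\geq 1$, deciding
whether a language has star height at most $h$ is \EXP-complete for deterministic
automata, and \TWOEXP-complete for non-deterministic automata and for regular
expressions. Hardness holds over a fixed alphabet, and even under the promise that
the star height is either one or greater than $h$.

The proof maps the runs of an automaton into a max monoid, and applies a divide
and conquer argument similar to the one behind Jecker's Ramsey theorem for finite monoids. This shows
that an expression with too few nested stars has to make a long sequence of hidden
choices, which we constrain to form a tiling.
\end{abstract}

\section{Introduction}

Eggan proposed to measure a regular language by its \emph{star height}, the least
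nesting depth of stars needed to define it, and proved that this measure is
unbounded~\cite{Eggan}. Dejean and Sch\"utzenberger showed that it is already
unbounded over two letters~\cite{DS}. Whether it is computable stayed open for
twenty-five years, until the work of Hashiguchi~\cite{Has82,Has88}, and the first
elementary algorithm is due to Kirsten~\cite{Kirsten}. The history of the problem
is told in~\cite{Pin}. We address the question that these results leave open:
\begin{quote}
\emph{Given a regular language $L$ and an integer $h$, how much space is needed
to decide whether $L$ has star height at most $h$?}
\end{quote}

Kirsten's algorithm uses exponential or doubly exponential space, depending on how
$L$ is given (see Appendix~\ref{app:upper}). To our knowledge, no lower bound
beyond \PSP{} was known in either case. We prove matching lower bounds, which
already hold for $h=1$. We start with three examples, and then present our results
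and the idea of their proof.

\subsection{Examples}

\subparagraph*{Nested stars that collapse}
The language $(a^*b)^*$ is equal to $\eps+(a+b)^*b$, so its star height is one. A
single star takes care of both loops.

\subparagraph*{Nested stars that do not collapse}
Now consider $(a^+cb^+d)^+$. An expression of height one that generates all of its
words has to iterate $a$ and $b$ with the same star. As a side effect, it also
generates a word in which an $a$ is directly followed by a $b$.

\subparagraph*{A hidden choice}
Finally, consider $((a^q)^+cb^+d)^+$. For every $0<x<q$, this language is
contained in
\[
a^x\,(a^q+a^{q-x}cb+b+da^x)^*\,d.
\]
The parameter $x$ is the offset at which the star cuts the blocks of $a$'s. It
cannot be seen in the words that we set out to generate. It can be seen in the
additional words, such as $a^xbd$. Therefore, by deciding which additional words
belong to a language, we can put constraints on the choices made by the
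expressions that define it.

\subsection{Star height problem}

The \emph{star height problem} asks, given $L$ and $h$, whether the star height
$\sh(L)$ of $L$ is at most $h$. The case $h=0$ amounts to testing finiteness.

\subparagraph{Related work}
Hashiguchi first solved the case $h=1$~\cite{Has82}, and then the general
case~\cite{Has88}. Kirsten reduced the problem to the limitedness of nested
distance desert automata~\cite{Kirsten}, and Boja\'nczyk later gave a shorter
proof of decidability based on games~\cite{Boj}. On the side of lower bounds, the
problem is \PSP-hard for non-deterministic automata~\cite{Kirsten}. If $h$ is part
of the input, it is \textsf{NP}-hard for deterministic automata, through its
connection with the cycle rank of directed graphs~\cite{Gruber}. The
\emph{generalised} star height, in which complementation is free, is a different
measure, and a recent preprint bounds it by three~\cite{OpenAI}.

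\subparagraph{Our contributions}
We determine the complexity of the problem for the three usual representations of
a regular language. All our reductions are polynomial-time many-one reductions.

\begin{restatable}{theorem}{ThmComplete}\label{thm:complete}
For every fixed $h\geq 1$, deciding whether $\sh(L)\leq h$ is \EXP-complete if
$L$ is given by a deterministic automaton, and \TWOEXP-complete if $L$ is given by
a non-deterministic automaton or by a regular expression. The same holds if $h$ is
part of the input.
\end{restatable}

The upper bounds are Kirsten's, and the lower bounds are new. The table lists the
bounds known to us.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l||c|c|}
\hline
Input & Deterministic automaton & Non-deterministic automaton\\\hline\hline
Upper bound & \EXP & \TWOEXP\\\hline
Previous lower bound & \textsf{NP} & \PSP\\\hline
New lower bound & \EXP & \TWOEXP\\\hline
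\end{tabular}
\end{center}

In fact, the star height is just as hard to approximate as it is to compute.

\begin{restatable}{theorem}{ThmGap}\label{thm:gap}
For every $h\geq 1$, there is an alphabet over which distinguishing the languages
satisfying $\sh(L)\leq 1$ from those satisfying $\sh(L)>h$ is \EXP-hard for
deterministic automata, and \TWOEXP-hard for non-deterministic automata and for
regular expressions.
\end{restatable}

\subsection{Max monoid and marks}

One step of our proof resembles that of Jecker's Ramsey theorem~\cite{Jecker}. There, the depth to
which iterations can be nested in a monoid is measured by its largest \emph{max
monoid}, that is, its largest submonoid isomorphic to an interval of integers with
the $\max$ operation. The basic case is solved by divide and conquer: after
splitting a word into parts, either every part contains the greatest element, and
the parts form a Ramsey decomposition, or the search resumes in a part that uses
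one element fewer.

\subparagraph{From levels to marks}
An expression of height $h$ yields an automaton whose states have levels in
$\{0,\ldots,h\}$, so each run yields a word over a max monoid. We apply a similar
algorithm to a run over $h+1$ nested loops. It finds two neighbouring factors with
the same maximal level, and they must share a state. Cutting the run at this state
produces a new accepted word with a visible defect, which we call a \emph{mark}.
Forcing a shared state by nested loops is a classical way to bound the star height
from below~\cite{Eggan,DS,McN}. What we add is that the mark has a \emph{value},
and that an expression of height one can choose this value freely
(Section~\ref{sec:marks}).

\subparagraph{From marks to computations}
We then arrange many nested loops in a grid. We reject a word if its only mark has
a forbidden value, or if its only two marks are neighbours and have incompatible
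values. An automaton checks this with little memory, as it never compares more
than two marks. An expression, on the other hand, commits to a value in every cell
at once, so its choices form a tiling (Section~\ref{sec:language}). Each row of the
tiling stores a counter. We use this counter to look for an error in a computation
of a Turing machine, following Meyer and Stockmeyer~\cite{MS}
(Section~\ref{sec:machines}).

\section{Definitions and notations}

We write $[i,j]$ for the set of integers from $i$ to $j$, and $\eps$ for the empty
word.

\subparagraph{Expressions}
Regular expressions are built from $\emptyset$, $\eps$ and letters by union
(written $+$), concatenation and star. The \emph{height} of an expression is its
nesting depth of stars, and $\sh(L)$ is the least height of an expression defining
$L$. We identify an expression with its language and a finite set with the union
of its elements, and $e^+$ abbreviates $ee^*$.

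\subparagraph{Levels}
Non-deterministic automata may have $\eps$-transitions. A path is \emph{closed}
if it has at least one transition and ends in its first state. An
\emph{$h$-levelling} of an automaton gives each state a level in $[0,h]$ so that,
on every closed path, the maximal level is positive and belongs to a single state
(which may be visited several times). The next lemma is the easy half of Eggan's
theorem relating star height to cycle rank~\cite{Eggan}.

\begin{lemma}\label{lem:levels}
If $\sh(L)\leq h$, then $L$ is recognised by an automaton with an $h$-levelling.
\end{lemma}

\begin{proof}
We proceed by induction on an expression. The automata for $\emptyset$, $\eps$ and
letters have no closed paths, and their states get level $0$. For a union we take
the disjoint union of the two automata. For a concatenation we also add
$\eps$-transitions from the final states of the first to the initial states of the
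second, and keep only the initial states of the first and the final states of the
second. Neither operation creates a closed path.

For $e^*$ we add a state $p$, with $\eps$-transitions from $p$ to the initial
states and from the final states to $p$, and we make $p$ the only initial and
final state. Its level is the height of $e^*$, which exceeds all other levels. A
closed path either visits $p$ or lies in the automaton for $e$.
\end{proof}

\subparagraph{Tiling systems}
Let $\Gamma$ be an alphabet, and let
$\Lambda=\Gamma\cup\{\$,\circ,\bullet\}$ be the set of \emph{labels}. A
\emph{tiling system} $\calT$ consists of
\begin{itemize}[nolistsep]
\item a set of \emph{tiles} $X=[1,q-1]$, and a \emph{width} $m=2^\ell$ with
$\ell\geq 2$;
\item a set $U(\lambda)\subseteq X$ of \emph{allowed} tiles for every label
$\lambda$;
\item two relations $\Hor,\Ver\subseteq X\times X$;
\item an \emph{idle} tile $\top$, which is allowed for every label except $\$$ and
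satisfies $(\top,\top)\in\Hor\cap\Ver$.
\end{itemize}
An \emph{input} is a word $\sigma=\sigma_1\ldots\sigma_r\in\$\Gamma^*$. Its
\emph{grid} has $r$ rows, and its columns are numbered from $0$ to $m-1$. In row
$i$, the first cell is labelled $\sigma_i$, the last one is labelled $\bullet$, and
the others are labelled $\circ$. A \emph{tiling} of $\sigma$ puts an allowed tile
in every cell, so that horizontal neighbours form pairs of $\Hor$ (from left to
right) and vertical neighbours form pairs of $\Ver$ (from top to bottom).

The system is \emph{blocking} if some input has no tiling. It is \emph{settling}
if, for some $B\in\mathbb{N}$ with $B\geq 1$, every input of length $B$ has a
tiling whose last row is idle. Such a tiling can be truncated, and it can be
extended by idle rows whatever the following letters are.

\section{Marks}\label{sec:marks}

We fix $h\geq 1$ and $q\geq 2$, and we build the words that will fill the cells of
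a grid. Subsection~\ref{sub:force} shows that an automaton with an $h$-levelling
cannot avoid marks. Subsection~\ref{sub:choose} shows that one star is enough to
choose their value.

\subparagraph{Contents}
A \emph{node} is a binary word of length at most $h$, and a \emph{leaf} is a node
of length $h$. The alphabet $I$ has two brackets $\langle_v$ and $\rangle_v$ for
each node $v$, and a letter $a_w$ for each leaf $w$. Let $A$ be the set of the
letters $a_w$. For leaves $w$ and other nodes $v$, we set
\[
C_w=\langle_w\,(a_w^q)^+\,\rangle_w,
\qquad
C_v=\langle_v\,(C_{v0}\,C_{v1})^+\,\rangle_v .
\]
The \emph{legal pairs} are the factors of length two that occur in $C_\eps$:
\[
\langle_v\langle_{v0},\quad \rangle_{v0}\langle_{v1},\quad
\rangle_{v1}\langle_{v0},\quad \rangle_{v1}\rangle_v,\quad
\langle_w a_w,\quad a_wa_w,\quad a_w\rangle_w .
\]
Let $M\subseteq I^2$ be the set of the other pairs. A \emph{mark} is an occurrence
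of a pair of $M$ in a word. A \emph{content} is a word over $I$ that
\begin{itemize}[nolistsep]
\item starts with $\langle_\eps$ and ends with $\rangle_\eps$;
\item has at most one mark;
\item has no factor $\langle_w a_w^i\rangle_w$ in which $i$ is not a multiple of
$q$.
\end{itemize}
A content is \emph{marked} if it has a mark, and \emph{plain} otherwise. Following
the legal pairs from $\langle_\eps$ shows that the plain contents are exactly the
words of $C_\eps$.

\subparagraph{Values}
Suppose that the mark of a content is a pair $a_wa_{w'}$. As there is no other
mark, it ends a factor $\langle_w a_w^i a_{w'}$, and its \emph{value} is
$i\bmod q$. Every other kind of mark has value $0$.

\subparagraph{Example}
For $h=1$ and $q=3$, the following contents are respectively plain, marked with
value $2$, and marked with value $0$:
\[
\langle_\eps\langle_0\,a_0^6\,\rangle_0\langle_1\,a_1^3\,\rangle_1\rangle_\eps,
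\qquad
\langle_\eps\langle_0\,a_0^5\,a_1\,\rangle_1\rangle_\eps,
\qquad
\langle_\eps\langle_0\,a_0^3\,\rangle_1\rangle_\eps .
\]

\subsection{Forcing a mark: divide and conquer algorithm}\label{sub:force}

\begin{lemma}\label{lem:force}
For every automaton with an $h$-levelling, there is a plain content $W$ with the
following property. If a path labelled $W$ leads from a state $p$ to a state $p'$,
then so does a path labelled by a marked content.
\end{lemma}

We first define $W$, and then give an algorithm that shortens any path labelled
$W$ into a path labelled by a marked content.

\subparagraph{Witness}
Let $n$ be the number of states. For leaves $w$ and other nodes $v$, let
\[
Y_w=a_w^{qn},
\qquad
Y_v=\big(\langle_{v0}\,Y_{v0}\,\rangle_{v0}\;\langle_{v1}\,Y_{v1}\,\rangle_{v1}\big)^n .
\]
We set $W=\langle_\eps Y_\eps\rangle_\eps$. Each $Y_v$ is the $n$th power of a
non-empty word. By the pigeonhole principle, every path labelled $Y_v$ therefore
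contains a closed path labelled by a positive power of that word.

\subparagraph{Algorithm}
Start with a path $\pi$ labelled $W$. Set $v=\eps$ and $j=h$, and let $\pi_\eps$
be the part of $\pi$ labelled $Y_\eps$. While $j>0$, do the following.
\begin{enumerate}[nolistsep]
\item Find a closed path $\gamma$ in $\pi_v$ labelled by a positive power of
$\langle_{v0}Y_{v0}\rangle_{v0}\langle_{v1}Y_{v1}\rangle_{v1}$. Let $\pi_{v0}$ and
$\pi_{v1}$ be the parts of $\gamma$ that read the first copies of $Y_{v0}$ and
$Y_{v1}$.
\item If both $\pi_{v0}$ and $\pi_{v1}$ visit a state of level $j$, choose such a
visit in each of them, delete the part of $\pi$ between the two visits, and return
the result.
\item Otherwise, replace $v$ with a child $v'\in\{v0,v1\}$ such that $\pi_{v'}$
visits no state of level $j$, and decrement $j$.
\end{enumerate}

\subparagraph{Proof of correctness}
Throughout the algorithm, $|v|=h-j$ and all states of $\pi_v$ have level at most
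$j$. If $j$ reached $0$, then $\pi_v$ would contain a closed path whose states all
have level $0$, which a levelling forbids. Hence the algorithm returns at step~2.
At that point $j$ is the maximal level on $\gamma$, so the two visits are to the
same state, and the result is a path with the same endpoints as $\pi$.

Its label is obtained from $W$ by deleting a factor that starts after a
$\langle_{v0}$ and ends before the next $\rangle_{v1}$. This creates one new pair
of adjacent letters. The index of the first letter extends $v0$, and the index of
the second extends $v1$. The only legal pair of this kind is
$\rangle_{v0}\langle_{v1}$. The first letter is not $\rangle_{v0}$, since it is
either $\langle_{v0}$ or a letter of $Y_{v0}$. So the label has exactly one mark.

Finally, a factor $\langle_wa_w^i\rangle_w$ with $i\geq1$ contains no mark, so it
was already a factor of $W$, and $q$ divides $i$. The label is thus a marked
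content. \qed

\subsection{Choosing the value: a single star}\label{sub:choose}

\begin{lemma}\label{lem:choose}
For every $x\in[1,q-1]$, there are two words $s_x,t_x\in I^*$ and a finite set
$Q_x\subseteq I^*$ such that the language $K_x=s_xQ_x^*t_x$ contains every plain
content, and every marked content in $K_x$ has value $x$.
\end{lemma}

\begin{proof}
Let $w_0=0^h$ and $w_1=1^h$ be the first and the last leaf, and set
\[
s_x=\langle_\eps\langle_0\cdots\langle_{w_0}\;a_{w_0}^{\,x},
\qquad
t_x=a_{w_1}^{\,q-x}\;\rangle_{w_1}\cdots\rangle_1\rangle_\eps .
\]
The set $Q_x$ consists of the words $a_w^q$, and of the words
$a_w^{q-x}\,g\,a_{w'}^x$ in which $g$ is a non-empty word of brackets such that
$a_w\,g\,a_{w'}$ has no mark. Such a word $g$ is a sequence of closing brackets
followed by a sequence of opening brackets, each of length at most $h+1$. Hence
$Q_x$ is finite.

Given a plain content, cut each maximal block $a_w^{qk}$ after its first $x$
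letters, and then after every $q$ further letters of the block. This factorises
the content as a word of $s_xQ_x^*t_x$.

Conversely, consider a marked content, factorised as a word of $s_xQ_x^*t_x$. No
factor contains a mark, and every cut lies between two letters of $A$. So the mark
is a pair $a_wa_{w'}$ that straddles a cut, and it ends an occurrence of
$\langle_wa_w^ia_{w'}$. The factor that contains this $\langle_w$ ends with
$\langle_wa_w^x$. The factors between it and the cut have no brackets, so they are
equal to $a_w^q$. Therefore $i\equiv x\pmod q$.
\end{proof}

\section{From tilings to star height}\label{sec:language}

We fix $h\geq 1$ and a tiling system $\calT$ with $q-1$ tiles and width
$m=2^\ell$. Let $D=\{0,1\}$, and let $\Sigma$ be the disjoint union of $\Lambda$,
$D$ and $I$. This alphabet depends only on $\Gamma$ and $h$, which we treat as
constants. The goal of the section is the following result.

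\begin{proposition}\label{prop:language}
There is a language $L\subseteq\Sigma^*$ with the following properties.
\begin{enumerate}[(a),nolistsep]
\item If $\calT$ is blocking, then $\sh(L)>h$.
\item If $\calT$ is settling, then $\sh(L)\leq 1$.
\item A regular expression for $L$ can be computed in time polynomial in $q$ and
$\ell$.
\item A deterministic automaton for $L$ can be computed in time polynomial in $q$
and $m$.
\end{enumerate}
\end{proposition}

We define $L$ first. We then prove (a) in Subsection~\ref{sub:lower}, (b) in
Subsection~\ref{sub:upper}, and (c) and (d) in Subsection~\ref{sub:size}.

\subparagraph{Well-formed words}
The \emph{address} of a cell is its column number, written on $\ell$ bits with the
least significant bit first. To encode the grid of an input, we list its cells row
by row, from left to right. For each cell we write its label, its address, and an
arbitrary content. The words obtained in this way are \emph{well-formed}, and all
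other words of $\Sigma^*$ are \emph{ill-formed}. A well-formed word determines its
input and the content of each cell, and it has at most one mark per cell.

\subparagraph{Faulty words}
Let $\Hor_0$ and $\Ver_0$ be obtained from $\Hor$ and $\Ver$ by adding all the
pairs over $[0,q-1]$ that contain a $0$. A well-formed word is \emph{faulty} if
one of the following holds:
\begin{description}[nolistsep]
\item[(F1)] it has exactly one mark, and the value of this mark is not a tile
allowed in its cell;
\item[(F2)] it has exactly two marks, and either they lie in horizontal neighbours
and their pair of values is not in $\Hor_0$, or they lie in vertical neighbours
and their pair of values is not in $\Ver_0$.
\end{description}
Thus the value $0$ is rejected when it is alone, but it is compatible with every
other value. We define $L$ as the set of all words of $\Sigma^*$ that are not
faulty. In particular, $L$ contains all ill-formed words.

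\subsection{Lower bound}\label{sub:lower}

We prove the contrapositive of (a). Suppose that $\sh(L)\leq h$, and let $\sigma$
be any input. By Lemma~\ref{lem:levels}, $L$ is recognised by an automaton with an
$h$-levelling. Let $W$ be the plain content given by Lemma~\ref{lem:force}, and
encode the grid of $\sigma$ with the content $W$ in every cell. This word has no
mark, so it is in $L$. We fix an accepting path for it.

For each cell $c$, Lemma~\ref{lem:force} gives a \emph{detour}: a path labelled by
a marked content, with the same endpoints as the part of the accepting path that
reads the content of $c$. Let $\tau(c)$ be the value of its mark.

Taking the detour in $c$ alone gives an accepted well-formed word with exactly one
mark. By (F1), $\tau(c)$ is a tile allowed in $c$, and in particular it is not
$0$. Taking the detours in two neighbouring cells gives an accepted well-formed
word with exactly two marks. By (F2), their values form a pair of $\Hor$ or of
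$\Ver$, as appropriate. Hence $\tau$ is a tiling of $\sigma$, and $\calT$ is not
blocking.

\subsection{Upper bound}\label{sub:upper}

To prove (b), we cover $L$ by finitely many expressions of height one, none of
which generates a faulty word. Only the well-formed words without marks require
$\calT$ to be settling, so we handle the other words first.

\begin{lemma}\label{lem:easy}
One can compute, in time polynomial in $q$ and $\ell$, an expression
$e\subseteq L$ of height one that contains every ill-formed word and every word of
$L$ with at least one mark.
\end{lemma}

\begin{proof}
For $x\in[1,q-1]$, we set
\[
[x]=\sum_{w\neq w'}\langle_w\,a_w^x(a_w^q)^*a_{w'},
\qquad
[0]=(M\setminus AA)+\sum_{w\neq w'}\langle_w\,(a_w^q)^+a_{w'} .
\]
In a well-formed word, the marks of value $x\in[0,q-1]$ are exactly the last two
letters of the factors in $[x]$. The expression $e$ is the union of four parts,
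each of height one and of polynomial size.

\emph{Ill-formed words.} Appendix~\ref{app:ill} gives such an expression for the
set of ill-formed words.

\emph{At least three marks.} We take $\Sigma^*M\Sigma^*M\Sigma^*M\Sigma^*$. It
contains no faulty word. It contains every well-formed word with at least three
marks, since marks in different cells do not overlap.

\emph{Two marks.} Let $\Theta=\Sigma\setminus(\Gamma\cup\{\$\})$ and
$\Lambda'=\{\circ,\bullet\}$. We take $\Sigma^*f\Sigma^*$ for all the following
expressions $f$:
\[
\begin{array}{lll}
1. & [x]\,I^*\Lambda' D^\ell I^*\,[y] & \text{for } (x,y)\in\Hor_0;\\[2pt]
2. & M\,\Theta^*\Lambda'\Theta^*\Lambda'\Theta^*\,M; & \\[2pt]
3. & [x]\,\Theta^*\Gamma\,\Theta^*\,[y] & \text{for } (x,y)\in\Ver_0;\\[2pt]
4. & \Lambda D^j\beta D^*I^*M\;\Sigma^*(\Gamma+\Gamma\Sigma^*\Lambda)\,
     D^j\beta' D^*I^*M & \text{for } 0\leq j<\ell,\ \{\beta,\beta'\}=D;\\[2pt]
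5. & M\,\Sigma^*\Gamma\Sigma^*\Gamma\Sigma^*\,M. &
\end{array}
\]
Every word with such a factor has at least two marks. For a well-formed word with
exactly two marks, the five lines say respectively that the marks lie
\begin{enumerate}[nolistsep]
\item in horizontal neighbours, with values in $\Hor_0$;
\item in the same row, at least two columns apart;
\item in consecutive rows, with values in $\Ver_0$;
\item in different rows and different columns;
\item at least two rows apart.
\end{enumerate}
One of these holds if and only if (F2) fails.

\emph{One mark.} Let $Z$ consist of the words $a_w^q$ and of the letters of
$\Sigma\setminus A$, and let $Z_I=Z\cap I^*$. For every label $\lambda$ and every
$x\in U(\lambda)$, we take
\[
Z^*\;\lambda\,D^\ell\,Z_I^*\;[x]\,A^*\;Z^* .
\]
Consider a well-formed word of $L$ with exactly one mark. By (F1), the value $x$ of
the mark is allowed for the label $\lambda$ of its cell. Apart from the two blocks
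that meet at the mark, every maximal block of letters $a_w$ lies between
$\langle_w$ and $\rangle_w$, so its length is a multiple of $q$. Hence the word
matches the expression.

Conversely, consider a well-formed word that matches the expression. It has a mark
of value $x$ in a cell labelled $\lambda$. Any mark of non-zero value ends a factor
$\langle_wa_w^ia_{w'}$ in which $q$ does not divide $i$. Its bracket cannot come
from a part matched by $Z^*$ or $Z_I^*$: these parts read the letters of $A$ in
blocks of $q$, and none of them is followed by a letter of $A$. So all the other
marks have value $0$, and neither (F1) nor (F2) holds.
\end{proof}

\subparagraph{Words without marks}
Suppose now that $\calT$ is settling, with bound $B$. For each input $\sigma$ of
length at most $B$ we choose a tiling $\tau_\sigma$, whose last row is idle if
$|\sigma|=B$. Let $E_\sigma$ be the expression obtained by encoding the grid of
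$\sigma$ with $K_{\tau_\sigma(c)}$ in place of the content of each cell $c$. It is
a concatenation of expressions of height at most one. If $|\sigma|=B$, we also set
\[
E'_\sigma=E_\sigma\;\Gamma\,0^\ell\;K_\top(\Lambda D^\ell K_\top)^* .
\]
This language has star height at most one as well, because
\[
K_\top(\Lambda D^\ell K_\top)^*
= s_\top\big(Q_\top+t_\top\Lambda D^\ell s_\top\big)^*t_\top .
\]

\subparagraph{Proof of correctness}
By Lemma~\ref{lem:choose}, each $K_x$ contains all plain contents. So a well-formed
word without marks belongs to $E_\sigma$ if its input $\sigma$ has length at most
$B$. Otherwise it belongs to $E'_\sigma$, where $\sigma$ is the prefix of length
$B$ of its input.

Conversely, let $u$ be a well-formed word of $E_\sigma$ or $E'_\sigma$. As
$K_x\subseteq I^*$, the first $|\sigma|$ rows of $u$ encode the grid of $\sigma$,
and the content of each cell $c$ in these rows belongs to $K_{\tau_\sigma(c)}$.
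The contents in any further rows belong to $K_\top$. Let $\tau$ be the tiling of
the input of $u$ obtained by extending $\tau_\sigma$ with idle rows. By
Lemma~\ref{lem:choose}, a mark of $u$ in a cell $c$ has value $\tau(c)$. Hence $u$
is not faulty.

It follows that $L$ is the union of $e$ and of the finitely many languages
$E_\sigma$ and $E'_\sigma$. Therefore $\sh(L)\leq 1$.

\subsection{Size}\label{sub:size}

\subparagraph{Regular expression}
For every tiling system, settling or not, we have
\[
L=e+(\Lambda D^\ell C_\eps)^* .
\]
Indeed, the words of the second term have no mark, so they are not faulty, and
they include every well-formed word without marks. Lemma~\ref{lem:easy} accounts
for the rest of $L$. The expression $C_\eps$ has size $O(q)$ for fixed $h$, which
proves (c).

\subparagraph{Deterministic automaton}
To check that a word is well-formed, an automaton keeps the following data:
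\begin{itemize}[nolistsep]
\item the column and the label of the current cell, and its position in the
address;
\item the last letter read, and whether the current content already has a mark;
\item the length modulo $q$ of the current block of letters $a_w$, and whether this
block follows $\langle_w$.
\end{itemize}
These data also give the value of each mark. In addition, the automaton counts the
marks up to three. For the first mark, it stores its value, its column, whether it
is allowed, and the number of rows started since, up to two. At the second mark, it
records whether the pair violates $\Hor_0$ or $\Ver_0$. It rejects exactly when the
word is well-formed and satisfies (F1) or (F2). There are constantly many items,
each with polynomially many values in $q$ and $m$, which proves (d).

\section{From Turing machines to tilings}\label{sec:machines}

It remains to show that settling systems are hard to tell from blocking ones. We
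use deterministic Turing machines with a single one-way infinite tape.

\begin{proposition}\label{prop:machines}
For every such machine $\calM$, there is an alphabet $\Gamma$ with the following
property. Given a word $z$ and $\ell\geq2$ such that $\calM$ halts on $z$ using at
most $2^{2^\ell}-3$ cells, one can compute, in time polynomial in $|z|$ and
$\ell$, a tiling system over $\Gamma$ of width $2^\ell$ that is settling if $\calM$
rejects $z$, and blocking if $\calM$ accepts $z$.
\end{proposition}

We write $m=2^\ell$ and $N=2^m$. We first describe an automaton with an $m$-bit
counter that detects errors in the computation of $\calM$. We then encode its runs
as tilings.

\subparagraph{Computation}
We write configurations in the usual way, over an alphabet $\Gamma$ made of the
tape symbols and of the pairs of a state and a tape symbol. We may assume that the
initial state is not halting, and that the head of a halting configuration is
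represented by one of two letters $\acc$ and $\rej$. We pad every configuration to
length $N-1$, so that its first and last cells are blanks that the head never
visits.

Let $c_0c_1c_2\ldots$ be the concatenation of the successive configurations on
$z$, and let $T$ be the first position at which $\acc$ or $\rej$ appears. Up to
position $T$, this word is determined by two conditions:
\begin{itemize}[nolistsep]
\item its first $N$ letters are a word $z'$ of length $|z|+O(1)$, computable from
$z$, followed by blanks;
\item $c_{i+N}=\delta(c_i,c_{i+1},c_{i+2})$ for $i\geq0$, where
$\delta:\Gamma^3\to\Gamma$ is the local rule of $\calM$.
\end{itemize}
A position $j$ of a word $y_0y_1\ldots$ over $\Gamma$ is an \emph{exit} if
$y_j=\rej$, or if $j<N$ and $y_j$ is not the letter required by the first
condition, or if $j\geq N$ and $y_j\neq\delta(y_{j-N},y_{j-N+1},y_{j-N+2})$.

\subparagraph{Counter automaton}
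We build a non-deterministic automaton $\calC$ with a counter that ranges over
$[0,N-1]$ and starts at $0$. Each transition reads one letter and performs one of
three operations:
\begin{itemize}[nolistsep]
\item \textsf{stay} leaves the counter unchanged;
\item \textsf{inc} adds one to it, and is only possible below $N-1$;
\item \textsf{wrap} sets it to $0$, and is only possible at $N-1$.
\end{itemize}
There is a final state $f$ without outgoing transitions, and all transitions into
$f$ perform \textsf{stay}. The letter $\$$ is read only from the initial state,
with \textsf{stay}, and leads to one of two modes.

In the first mode, $\calC$ compares the letters that it reads with $z'$ followed by
blanks. It performs \textsf{inc} on a matching letter, and moves to $f$ on any other
letter. In the second mode, $\calC$ skips letters with \textsf{stay}, and may move
to $f$ on $\rej$. It may also guess a position $i$. It then performs \textsf{inc}
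from $y_i$ on, stores $y_i,y_{i+1},y_{i+2}$, and eventually performs \textsf{wrap},
which must happen on $y_{i+N-1}$. It moves to $f$ if the next letter differs from
$\delta(y_i,y_{i+1},y_{i+2})$.

Finally, we remove every transition that reads $\acc$ and does not enter $f$. The
automaton has $O(|z|+1)$ states and transitions. It can only enter $f$ at an exit,
and it can do so at every exit that has no $\acc$ before it.

\subparagraph{Tiles}
Besides $\top$, the tiles are the triples $(t,\beta,\gamma)$ made of a transition
$t$ of $\calC$ and two bits, with $\beta=0$ if $t$ reads $\$$. Here $\beta$ is one
bit of the counter before $t$, and $\gamma$ is the incoming carry. We number the
tiles from $1$ to $q-1$. The tile $(t,\beta,\gamma)$ is allowed
\begin{itemize}[nolistsep]
\item for $\lambda\in\Gamma\cup\{\$\}$ if $t$ reads $\lambda$, and $\gamma=0$
exactly when $t$ performs \textsf{stay};
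\item for $\circ$ in all cases;
\item for $\bullet$ if $\beta\wedge\gamma=1$ exactly when $t$ performs
\textsf{wrap}.
\end{itemize}
The idle tile is allowed for all labels but $\$$. Besides $(\top,\top)$, the two
relations contain the following pairs:
\[
\begin{array}{lll}
\Hor: & \big((t,\beta,\gamma),\,(t,\beta',\beta\wedge\gamma)\big); & \\[2pt]
\Ver: & \big((t,\beta,\gamma),\,(t',\beta\oplus\gamma,\gamma')\big)
  & \text{if $t'$ leaves the state that $t$ enters;}\\[2pt]
      & \big((t,\beta,\gamma),\,\top\big) & \text{if $t$ enters $f$.}
\end{array}
\]

\subparagraph{Proof of correctness}
By $\Hor$ and the sets of allowed tiles, each row of a tiling is either idle, or
describes one transition that reads the letter of the row, together with a counter
value at which it is possible. The first row is not idle, and its counter is $0$.
The relation $\Ver$ passes the state and the new counter value on to the next row.
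It allows an idle row only below an idle row or below a transition into $f$. Hence
the tilings of an input correspond to the runs of $\calC$ that either read the
whole input, or reach $f$ on a prefix of it. In the second case the remaining rows
are idle.

Suppose that $\calM$ accepts $z$, and consider the input $\$c_0\ldots c_T$. It has
no exit, so no run reaches $f$. Its last letter is $\acc$, which can only be read
by entering $f$, so no run reads the whole input either. The system is blocking.

Suppose that $\calM$ rejects $z$, and consider any input $\$y_0\ldots y_{T+1}$. If
$y_0\ldots y_T=c_0\ldots c_T$, then $y_T=\rej$ and $T$ is an exit. Otherwise, the
first position at which the two words differ is an exit. In both cases there is no
$\acc$ before this exit, so $\calC$ reaches $f$ before reading $y_{T+1}$. This gives
a tiling whose last row is idle, and the system is settling with $B=T+3$. \qed

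\medskip
We can now prove the two theorems.

\ThmGap*

\begin{proof}
Let $\calM$ decide an \EXP-complete problem in space $2^{p(n)}$, for a polynomial
$p$. Given $z$, take the least $\ell\geq2$ such that $2^\ell\geq p(|z|)+2$. The
width $m=2^\ell$ is then polynomial in $|z|$. By
Propositions~\ref{prop:machines} and~\ref{prop:language}, we obtain in polynomial
time a deterministic automaton whose language $L$ satisfies $\sh(L)\leq1$ if
$\calM$ rejects $z$, and $\sh(L)>h$ if $\calM$ accepts $z$.

Now let $\calM$ decide a \TWOEXP-complete problem in space $2^{2^{p(n)}}$, and take
$\ell=p(|z|)+2$. The same propositions give in polynomial time a regular
expression, and hence a non-deterministic automaton, with the same property.

Both classes are closed under complement. The alphabet depends only on $h$ and on
the two machines, and we may use one alphabet $\Gamma$ for both.
\end{proof}

\ThmComplete*

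\begin{proof}
A procedure that decides whether $\sh(L)\leq h$ distinguishes the two cases of
Theorem~\ref{thm:gap}, which gives the lower bounds. The upper bounds are recalled
in Appendix~\ref{app:upper}.
\end{proof}

\appendix

\section{Known upper bounds for the star height problem}\label{app:upper}

The membership part of Theorem~\ref{thm:complete} rests on two results
of~\cite{Kirsten}. They are not used anywhere else in the paper.

\begin{theorem}[Kirsten]
From a deterministic automaton with $n$ states and an integer $h$, one can
construct a nested distance desert automaton with $2^{O((h+1)n)}$ states that is
limited if and only if the language has star height at most $h$. The limitedness
of nested distance desert automata is decidable in polynomial space.
\end{theorem}

By state elimination, the language of an automaton with $n$ states has star height
at most $n$, so we may assume that $h\leq n$. The problem is therefore in \EXP{} for
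deterministic automata. A non-deterministic automaton or a regular expression can
be turned into a deterministic automaton of exponential size, which gives the
bound \TWOEXP.

\section{An expression for the ill-formed words}\label{app:ill}

We prove the claim used in Lemma~\ref{lem:easy}. Let
$\Gamma_{\$}=\Gamma\cup\{\$\}$ and $\Lambda'=\{\circ,\bullet\}$.

\begin{lemma}
The set of ill-formed words is defined by an expression of height one that can be
computed in time polynomial in $q$ and $\ell$.
\end{lemma}

\begin{proof}
We list five kinds of defects, none of which occurs in a well-formed word.
\begin{enumerate}
\item The word is empty, or does not start with $\$$, or has a $\$$ at another
position, or does not end with $\rangle_\eps$, or has a factor of length two
outside
$\Lambda D\cup DD\cup D\langle_\eps\;\cup\;II\;\cup\;\rangle_\eps\Lambda$.
\item It has a factor in $D^{\ell+1}$, or in $\Lambda D^jI$ for some $j<\ell$.
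\item It has a factor in $\langle_w a_w^j(a_w^q)^*\rangle_w$ with $0<j<q$, or a
factor in $MI^*M$, or a factor of length three with two marks.
\item It has a factor in $\Gamma_{\$}D^*1$, in $\bullet D^*0$, in
$(\Gamma_{\$}+\circ)D^*I^*\Gamma$ or in $\bullet D^*I^*\Lambda'$, or it has a suffix
in $(\Gamma_{\$}+\circ)D^*I^*$.
\item It has a factor in $uI^+\Lambda'v$, where $u,v\in D^\ell$ and the number $v$
is not $u+1$.
\end{enumerate}
Conversely, consider a word without defects. By the first three items, it is a
sequence of cells, each made of a label, $\ell$ digits and a content. By the first
and fourth items, its labels form a word of
$\$\,{\circ}^*{\bullet}\,(\Gamma\,{\circ}^*{\bullet})^*$, and each row starts with
address $0$ and ends with address $m-1$. By the fifth item, the addresses within a
row increase by one at each step. So the word is well-formed.

The first four items translate directly into expressions of height one and of
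polynomial size. For the fifth, write $u=u_0\ldots u_{\ell-1}$ and
$v=v_0\ldots v_{\ell-1}$. Then $v\neq u+1$ if and only if $u=1^\ell$, or there is a
position $j$ such that
\begin{itemize}[nolistsep]
\item $u_i=1$ for all $i<j$, and $v_j=u_j$; or
\item $u_i=0$ for some $i<j$, and $v_j\neq u_j$.
\end{itemize}
After choosing $j$, the bit $u_j$ and, in the last case, the position $i$, we are
left with $O(\ell^2)$ cases. Each of them fixes some digits of $u$ and $v$ and
leaves the others free. It is therefore described by an expression of height one
and of size $O(\ell)$.
\end{proof}

\end{document}
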